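\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Closed minimal hypersurfaces]{Closed minimal hypersurfaces in complete manifolds of finite volume}
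\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a complete non-compact manifold of finite volume and dimension at least four, the smooth closed immersed minimal hypersurfaces have dense union. In particular there are infinitely many. No curvature bound, condition on the ends or genericity is assumed. The hypersurfaces are glued together near a bounded domain on which every vector field that expands areas is a Killing field.
\end{abstract}

\maketitle

\section{Introduction}

Thorbergsson \cite{Th} and Bangert \cite{Ba} found a closed geodesic on each complete surface of finite area. This geodesic may have to cross itself, as it does on the hyperbolic sphere with three cusps. Chambers and Liokumovich \cite{CL} proved that a complete manifold $M^{n+1}$ of finite volume contains an embedded minimal hypersurface of finite area. Their hypersurface may be non-compact, and for $n\geq 7$ it may be singular. We show that for $n\geq3$ both defects disappear if self-intersections are allowed, and that one then obtains infinitely many hypersurfaces.

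A \emph{domain} is a bounded connected open set with smooth boundary. A vector field $Y$, possibly with distributional coefficients, is \emph{expanding} if its divergence along every smooth local field of hyperplanes is non-negative. We call a domain $U\subset M$ \emph{rigid} if the mean curvature vector of $\partial U$ points strictly outwards, and every expanding field on $U$ is the restriction of a Killing field of $M$.

\begin{theorem}\label{main}
Let $M^{n+1}$ be a complete Riemannian manifold, $n+1\geq 4$, and let $U\subset M$ be a rigid domain. For every $\varepsilon>0$ there is a smooth, closed, connected, immersed minimal hypersurface at Hausdorff distance less than $\varepsilon$ from $U$.
\end{theorem}

\begin{remark}
We compare this with Theorem 1.1 of \cite{CL}.

1. The hypersurfaces are compact and have no singular points, in every dimension. As $\varepsilon\to0$ we get infinitely many distinct images in one compact set.

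2. They are not embedded, and the proof does not cover dimension three.

3. Rigid domains take the place of the sets of small boundary and large width used in \cite{CL}. Some condition on expanding fields is necessary, since $\int_\Gamma\dv_\Gamma Y=0$ on every closed minimal hypersurface $\Gamma$.
\end{remark}

Rigid domains exist under the volume hypotheses of \cite{CL}.

\begin{theorem}\label{rigid}
Let $M^{n+1}$, $n+1\geq4$, be complete, connected and non-compact. Suppose that it is exhausted by domains $D_j$ with $\Hn(\partial D_j)\to0$. Then every compact subset of $M$ lies in a rigid domain.
\end{theorem}

The coarea formula gives such an exhaustion when $\liminf_{r\to\infty}\mathrm{Vol}(B_r(x))/r=0$. Hence we have the following.

\begin{corollary}\label{cor}
A complete non-compact Riemannian manifold of finite volume and dimension at least four contains infinitely many smooth closed immersed minimal hypersurfaces. Their union is dense.
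\end{corollary}

Earlier results for general metrics come from min-max theory. Gromov \cite{Gr} and Song \cite{So2} showed that a compact domain with no mean convex foliation meets a minimal hypersurface of finite area. For $n\le6$, Stryker \cite{St} sharpened the width hypothesis of \cite{CL} and localized min-max with index bounds. Prescribed mean curvature is treated in \cite{CDLZZ}. These hypersurfaces need not be compact.

Closed minimal hypersurfaces were found under conditions on the ends by Montezuma \cite{Mo}, and in cusped hyperbolic $3$-manifolds by Collin--Hauswirth--Mazet--Rosenberg \cite{CHMR}. Song proved Yau's conjecture for closed manifolds with $n\leq 6$ in \cite{So1}. In \cite{So2} he extended it to cusped hyperbolic $3$-manifolds and to manifolds of finite volume that are thick at infinity. Thickness means that connected complete minimal hypersurfaces of finite area are \emph{assumed} to be compact. As far as I know, it was open whether every manifold in Corollary \ref{cor} contains even one closed minimal hypersurface.

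Our proof is a gluing construction, and it borrows several ideas. Small necks act as point forces, as in the doublings of Kapouleas \cite{Ka}. Many of them average to a potential, as in Cioranescu--Murat \cite{CM}. The necks we use are of the kind built by Fakhi and Pacard \cite{FP}. Closing up many well distributed pieces is in the spirit of Kahn--Markovic \cite{KM}. The duality between equilibria and expanding motions is classical for tensegrities \cite{RW}. Mean concave exhaustions appear in \cite{Gr} and in the work of Bi--Zhu and Das, see \cite{Da}.

\section{Structure of proof}

\subsection{A balanced family of hypersurfaces}
Theorem \ref{rigid} is proved in Section \ref{s:rigid}. In Section \ref{s:stack} the Hahn--Banach theorem turns rigidity into a weighted family of closed hypersurfaces near $U$, called a balanced stack. Its leaves are minimal outside $U$. At each point of $U$ their weighted mean curvature vectors add up to zero.

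\subsection{Connectors}
Where $n+2$ leaves almost meet, we join them by a minimal hypersurface of small size $\tau$ with $n+2$ planar ends (Section \ref{s:conn}). It acts on them as a spring. We take finitely many leaves and place connectors at random, so that the springs cancel the mean curvature on average.

\subsection{The soft directions}
The springs resist every displacement except those induced by vector fields of $M$. For these soft directions we have only $L^2$ estimates, which lose a power of $\tau$. In Section \ref{s:glue} we add an artificial force that removes the soft directions. We then adjust the stack until this force is smaller than any given power of $\tau$. In Section \ref{s:final} the $L^2$ estimates suffice to remove it.

\subsection{Open questions}\

1. Does Corollary \ref{cor} hold in dimension three? There the ends of a connector grow logarithmically, and our errors would be only logarithmically small.

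2. Can the hypersurfaces be chosen embedded?

3. Does the width hypothesis of \cite[Theorem 1.1]{CL} alone give a closed minimal hypersurface?

\section{Preliminaries}

Throughout, $m=n+1\geq4$, $q=n+2$, $\alpha=1/2$, and $M$ is connected.

\medskip
\begin{tabular}{ll}
$N_s(U)$ & the $s$-neighbourhood of $U$\\
$P(E)$ & the perimeter of $E$ in $M$\\
$S(Y)$ & the symmetric part of $\nabla Y$\\
$\kk$ & the space of Killing fields of $M$\\
$\|\cdot\|_{j;s}$, $\|\cdot\|_{j,\alpha;s}$ & $C^j$ and $C^{j,\alpha}$ norms, with lengths measured in units of $s$
\end{tabular}

\subsection{Variations}
Let $\Gamma$ be a closed immersed hypersurface with unit normal $\nu$. Put $A=\nabla\nu$ and $H=\operatorname{tr}A$. We write the derivative of the area of the normal graph of $u$, in the direction $v$, as $\int_\Gamma\cM(u)v$. Thus $\cM(0)=H$ and
\[ D\cM(0)=J=-\Delta-V,\qquad V=|A|^2+\mathrm{Ric}(\nu,\nu)-H^2 .\]
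Let $Y^\sharp(u)$ be the rate of change of $u$ under the flow of $Y$. Then $\int\cM(u)Y^\sharp(u)$ is the integral over the graph of the tangential divergence of $Y$.

The second derivative of area along $\exp(sZ)$, where $Z=w\nu+Z^\top$, is
\begin{align}
Q_\Gamma(Z)&=\int_\Gamma|(\nabla Z)^\perp|^2+(\dv_\Gamma Z)^2-\operatorname{tr}\big[((\nabla Z)^\top)^2\big]-\operatorname{tr}_\Gamma \mathrm{Rm}(\cdot,Z,Z,\cdot)\label{Q1}\\
&=\int_\Gamma wJw+H\big(A(Z^\top,Z^\top)-2Z^\top\cdot\nabla w\big).\label{Q2}
\end{align}

\subsection{Stacks}
Fix a domain $U$ and $\varepsilon>0$.

\begin{definition}
A \emph{stack} consists of the following data:
\begin{itemize}
\item a finite union $W=\bigsqcup\Gamma_j\times I_j$, with $\Gamma_j$ closed $n$-manifolds and $I_j$ disjoint open intervals;
\item a local diffeomorphism $\iota:W\to N_{\varepsilon/2}(U)$;
\item a function $t$ on $W$ of Sobolev class $H^{m+12}$ that maps each $\{y\}\times I_j$ diffeomorphically onto $I_j$;
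\item a weight $0\le\theta\in C_c^\infty(\bigcup I_j)$.
\end{itemize}
The level sets of $t$ are the \emph{leaves}. Each leaf must be transverse to $\partial U$. Its part outside $U$ must be minimal and strictly stable for the Dirichlet problem.
\end{definition}

We pull back the metric to $W$ and put $\nu=\nabla t/|\nabla t|$, $\vartheta=\theta(t)|\nabla t|$ and $W_x=\iota^{-1}(x)$. We denote a stack by its measure $\mu=\theta\,dt\,d\Hn=\vartheta\,d\mathrm{Vol}$. Stacks are added by disjoint union and scaled by scaling $\theta$. The \emph{force} of $\mu$ is
\[F_\mu(x)=\sum_{W_x}\vartheta H\nu,\qquad\text{so that}\quad\int_U F_\mu\cdot Y=\int\dv_\Gamma Y\,d\mu .\]
A stack is \emph{balanced} if $F_\mu=0$. It is \emph{full} if, for each $x\in\overline U$, the normals at the points of $W_x\cap\{\vartheta>0\}$ are $\varepsilon_*$-dense in the unit sphere. Here $\varepsilon_*(n)$ is a sufficiently small constant.

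\subsection{Planar ends}
Let $\mathsf g$ be the positive fundamental solution of $-\Delta$ on $\R^n$. A \emph{planar end} with normal $\nu$, height $b$ and flux $a$ is a minimal graph over the complement of a ball in $\{x\cdot\nu=b\}$, given by a function $a\mathsf g+O(|x|^{1-n})$. Let $\cC\subset\R^m$ be a two-sided minimal hypersurface made of a compact part, possibly with boundary, and finitely many planar ends.

We use the following standard facts about the H\"older spaces $C^{j,\alpha}_\beta$ of functions of size $(1+|x|)^\beta$, for $2-n<\beta<0$ (see \cite{LM,FP}).
\begin{itemize}
\item The operator $J:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta-2}$, with Dirichlet condition, is Fredholm of index zero. Its kernel consists of the decaying Jacobi fields, and its range is their annihilator.
\item If the kernel is trivial, we call $\cC$ \emph{nondegenerate}. The Dirichlet problems on its truncations at large radii then have uniformly bounded inverses.
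\item On the catenoid the kernel is given by the translations orthogonal to the axis.
\end{itemize}

\subsection{Overdetermined operators}
The next lemma goes back to Smith \cite{Sm}.

\begin{lemma}\label{param}
Let $\mathcal D$ be a differential operator of order $j$ with smooth coefficients on $\overline U$, whose symbol is injective at every non-zero complex covector. Then $Y=\mathcal R\mathcal DY+\mathcal R'Y$, where $\mathcal R$ gains $j$ derivatives and $\mathcal R'$ gains one, on all spaces $W^{s,p}(U)$ with $s\in\mathbb Z$ and $1<p<\infty$.
\end{lemma}

\begin{proof}
For $\mathcal D=\nabla$, use the regularized Poincar\'e operators of \cite{CMc} in charts. Iteration gives the case $\mathcal D=\nabla^l$. In general, the Nullstellensatz and a partition of unity give $\nabla^{j+l}=\mathcal D'\mathcal D$ modulo lower order terms, for some $l$ and some $\mathcal D'$ of order $l$.
\end{proof}

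\subsection{Poisson processes}
We use Mecke's formula for moments and the Poincar\'e inequality \cite[Theorems 4.4 and 18.7]{LP}. By the latter, a functional that changes by at most $1$ when a point is added has variance at most the total intensity.

We also use Bernstein's inequality \cite[Theorem 1.4]{Tr}, which passes to Poisson sums by approximation. Consider a Poisson sum of symmetric $d\times d$ matrices of norm at most $a$, whose squares have an expected sum of norm at most $Ca$. It deviates from its mean by more than $s\le1$ with probability at most $2de^{-cs^2/a}$.

\section{Existence of rigid domains}\label{s:rigid}

If $Y$ is expanding, then $S(Y)$ is a measure and $|S(Y)|\le C\dv Y$. So $Y$ locally has bounded deformation, and in particular $Y\in L^1_{loc}$ \cite{TS}.

Put $\Psi(v)=v/\sqrt{1+|v|^2}$. The derivative $D\Psi=(1+|v|^2)^{-1/2}(I-\Psi\otimes\Psi)$ is a non-negative combination of orthogonal projections onto hyperplanes.

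\begin{lemma}\label{flux}
Let $Y$ be expanding on a domain $U$. Then $\dv\Psi(Y)$ is a non-negative measure of mass at most $\Hn(\partial U)$, and $P(\{Y=0\})\le\Hn(\partial U)$.
\end{lemma}

\begin{proof}
For every smooth $Z$ we have
\[\dv\Psi(Y+Z)\geq\langle D\Psi(Y+Z),\nabla Z\rangle .\]
This is clear if $Y$ is smooth. In general it follows by mollifying $Y$, which preserves the expanding condition up to an error tending to zero in $L^1_{loc}$. Since $|\Psi|\le1$, the left side has integral at most $\Hn(\partial U)$. Taking $Z=0$ proves the first claim.

Now replace $Y$ by $\lambda Y$ and let $\lambda\to\infty$. Dominated convergence gives $\int_{\{Y=0\}}\dv\Psi(Z)\le\Hn(\partial U)$. Here $\Psi(Z)$ is an arbitrary smooth field of length less than $1$.
\end{proof}

\begin{lemma}\label{concave}
Let $M$ be as in Theorem \ref{rigid} and fix a small ball $B$. Every compact set $K\supset B$ lies in a strictly mean concave domain $U$, with $\Hn(\partial U)$ as small as we wish, that has the following property. If $B\subset E\subset U$ and $P(E)\le\Hn(\partial U)$, then $E=U$ up to a null set.
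\end{lemma}

\begin{proof}
Fix a domain $K'\supset K$ and let $D=D_j$ with $j$ large. Choose a smooth $h>0$ on $\overline D$ with $h\le1$ on $K'$, $h>|H_{\partial D}|$ on $\partial D$, and $\int_D h\le\Hn(\partial D)$. Let $\Omega$ minimize $P(E)+\int_Eh$ among the sets $B\subset E\subset D$.

Then $P(\Omega)\le2\Hn(\partial D)$, so $K'\setminus\Omega$ has small volume by the relative isoperimetric inequality. Comparison with $\Omega\cup B_s(x)$ gives the usual lower density bound for the complement of $\Omega$. Hence $\Omega$ contains a neighbourhood of $K$. The hypersurfaces parallel to $\partial D$ are barriers, so $\overline\Omega\subset D$. Thus $\Omega$ is connected, and $H=-h$ on the regular part of $\partial\Omega$. That part contains every point touched by a ball \cite{Ma}.

Let $d=\dist(\cdot,\Omega)$. On a thin collar $\{0<d<d_0\}$, the function $d$ has smooth upper supports with Laplacian at most $-c<0$ and Hessian at most $C/d$. So for large $l$ the Hessian of $-d^{-l}$ has negative trace on every hyperplane, locally uniformly and in the sense of upper supports. Such functions are uniform limits of smooth functions with the same property \cite[Proposition 2]{Wu}. Let $f$ be one, with $|f+d^{-l}|<1$. Put $U=\overline\Omega\cup\{f<a\}$ for a very negative regular value $a$. This set is strictly mean concave. It is connected because $f$ has no local minimum.

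Let $\Omega\subset E\subset U$. Apply the divergence theorem on $U\setminus E$ to $\min(d/s,1)\Psi(\lambda\nabla f)$, and let $s\to0$. The collar is covered by normal segments from regular points, with Jacobian at most $1$. So the cutoff contributes at most $\Hn(\partial^*E\cap\partial\Omega)$ in the limit. Letting $\lambda\to\infty$ gives
\[P(E)-\Hn(\partial U)\geq\liminf_{\lambda\to\infty}\int_{U\setminus E}-\dv\Psi(\lambda\nabla f).\]
By Fatou's lemma the right side is positive unless $E=U$. In particular $\Hn(\partial U)\le P(\Omega)$. Finally, if $B\subset E\subset U$, then
\[P(E)\geq P(E\cup\Omega)+P(E\cap\Omega)-P(\Omega)\geq P(E\cup\Omega)+\int_{\Omega\setminus E}h.\qedhere\]
\end{proof}

\begin{lemma}\label{hull}
Every strictly mean concave domain has a smooth full stack.
\end{lemma}

\begin{proof}
By compactness it suffices to find a stack through a given $p\in\overline U$ whose normal at $p$ is close to a given generic direction. For $p\in U$, use small spheres.

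Let $p\in\partial U$. By scaling and the implicit function theorem, there is a small minimal disc tangent to $\partial U$ at $p$ whose second fundamental form there is the trace-free part of that of $\partial U$. Extend it to a minimal foliation. We get coordinates, orthonormal at $p=0$, in which the planes $x_m=\mathrm{const}$ are minimal and $U=\{x_m<\phi(x')\}$ with $\nabla^2\phi(0)>0$.

Take the part of a vertical catenoid lying above a plane slightly higher than its waist. The Jacobi field $\nu_m$ has a positive lower bound there, so this piece is stable and nondegenerate. Translate it to pass through $0$ with the given normal line. Scale it by $\epsilon$ and truncate it at a small fixed radius $r_0$.

Its mean curvature in $M$ is $O((\epsilon/\mathsf r)^{n-1})$, where $\mathsf r=\epsilon+|x|$. In the weighted norms with $\beta=-1/4$, its Jacobi operator is within $O(r_0)$ of the Euclidean one. A contraction therefore makes it minimal, by a displacement $O(\epsilon^2\mathsf r^{-1/4})$ with the corresponding derivative bounds. The result is strictly stable, since the lowest eigenvalue cannot cross zero along a path of invertible operators. A small vertical shift of the initial piece makes it pass through $p$.

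Both boundary spheres lie in $U$. The piece meets $\partial U$ only where $\mathsf r\sim\epsilon$ or $\mathsf r\sim\sqrt\epsilon$. In the first region it is much steeper than $\phi$, and in the second much flatter. So it is transverse to $\partial U$. Cap off the two boundary spheres inside $U$. Thicken the resulting immersed sphere to a foliation which is minimal near the strictly stable piece.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The spaces of Killing fields on the $D_j$ are finite dimensional and decrease with $j$, so they stabilize. By Lemma \ref{concave} we can thus fix a strictly mean concave $U_0\supset B$ all of whose Killing fields extend to $M$. Let $\mu$ be a smooth full stack for $U_0$. If $Y$ is expanding near its support, then
\[|S(Y)|(U_0)\le C\int\dv_\Gamma Y\,d\mu=C\int_{U_0}F_\mu\cdot Y\le C\dist_{L^1(U_0)}(Y,\kk).\]

Let $U_j$ be an exhaustion given by Lemma \ref{concave}, with $\Hn(\partial U_j)\to0$. Suppose that infinitely many $U_j$ carry expanding fields $Y_j$ that are not Killing on $U_0$. Normalize them so that $\|Y_j\|_{L^1(U_0)}=\dist(Y_j,\kk)=1$. They are bounded in $BD(U_0)$, so a subsequence converges in $L^1(U_0)$ to an expanding field $Y\notin\kk$ \cite{TS}. By Lemma \ref{flux}, $\dv\Psi(\lambda Y)=0$ for all $\lambda>0$. Dividing by $\lambda$ and letting $\lambda\to0$ gives $\dv Y=0$. So $S(Y)=0$, a contradiction.

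Hence, for large $j$, an expanding field on $U_j$ vanishes on $U_0$ after subtracting an element of $\kk$. Its zero set contains $B$ and has perimeter at most $\Hn(\partial U_j)$. By Lemma \ref{concave} the zero set is all of $U_j$.
\end{proof}

\section{Balanced stacks}\label{s:stack}

From now on $U$ is rigid. Given a stack, choose finitely many $\zeta_i\in C^\infty_c(\{\vartheta>0\})$ with $\iota$ injective on each support. Small functions $\psi=(\psi_i)$ on $M$ deform the stack, by replacing $t$ with $t+\sum\zeta_i\,\psi_i\circ\iota$. The new force is a function of the $2$-jet of $\psi$. Let $\sL$ be its linearization.

\begin{lemma}\label{control}
There is a smooth full stack $\mu_0$, with functions $\zeta_i$, such that $\sL:W_0^{j+2,p}(U)\to W_0^{j,p}(U)$ has range $\kk^\perp$ for all $j\geq0$ and $1<p<\infty$.
\end{lemma}

\begin{proof}
Start with Lemma \ref{hull}. Choose the $\zeta_i$ so that the normals on $\bigcup\{\zeta_i\ne0\}$ are still $\varepsilon_*$-dense. Up to non-zero factors, the symbol of $\sL^*$ has components $(\xi\cdot\xi-(\xi\cdot\nu)^2)(Y\cdot\nu)$. If they all vanish, then the cubic $((\xi\cdot\xi)|\nu|^2-(\xi\cdot\nu)^2)(Y\cdot\nu)$ in $\nu$ is zero, so $\xi=0$ or $Y=0$. By Lemma \ref{param} and duality, $\sL$ has closed range. Its annihilator $\ker\sL^*\supset\kk$ is a finite dimensional space of smooth fields.

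Let $Y\in\ker\sL^*\setminus\kk$. By rigidity $Y$ is not Killing. So $\int_\Gamma\dv_\Gamma Y\neq0$ for some small flat ellipsoid $\Gamma\subset U$. This integral tends to $0$ as $\Gamma$ shrinks to a point, so some ellipsoid is not a critical point of it. Adding a stack around that ellipsoid, with cutoffs covering it, makes $\ker\sL^*$ smaller. After finitely many steps $\ker\sL^*=\kk$.
\end{proof}

\begin{lemma}\label{pancake}
Let $\sigma\geq0$ be smooth and compactly supported on the unit sphere bundle of $U$. There are stacks in a compact subset of $U$ such that $\sum_{W_x}\vartheta\,a(x,\nu)\to\int\sigma a\,d\nu$ in $C^\infty$, for every smooth $a$ which is even in $\nu$.
\end{lemma}

\begin{proof}
By a partition of unity and Riemann sums in $\nu$, it suffices to approximate a smooth density on a family of parallel hyperplanes in a chart. Take a thin stack around a small flat ellipsoid parallel to them, and average its translates against a smooth weight. The average is a convolution. After normalization it converges smoothly as the ellipsoid becomes flat and small. Each average is in turn a smooth limit of Riemann sums, which are stacks.
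\end{proof}

For $X\in H^1(U)$, let $Q_\mu(X)$ be the integral of \eqref{Q2} against $\theta\,dt$. Here $Z=X$ in $U$, and $w$ is continued as a Jacobi field on the part of each leaf outside $U$.

The tensors $T\otimes\nu$ with $T\perp\nu$ span the trace-free matrices. So, for a full stack, the derivatives of $X\cdot\nu$ along the leaves determine the trace-free part $\nabla^0X$ of $\nabla X$, up to terms of order zero. Lemma \ref{param} applies to $\nabla^0$. Hence $Q_\mu(X)\geq c\|X\|_{H^1}^2-C\|X\|_{L^2}^2$, and $Q_\mu$ is a Fredholm form. If $\mu$ is balanced, then $\kk\subset\ker Q_\mu$.

\begin{proposition}\label{balanced}
There is a balanced stack $\mu$, with $\mu_0$ as a summand, such that $\ker Q_\mu=\kk$.
\end{proposition}

\begin{proof}
The forces of stacks form a convex cone in $\mathcal V=H_0^{m+10}(U)\cap\kk^\perp$. By Lemma \ref{control} and the implicit function theorem, the forces of small deformations of $\mu_0$ fill a neighbourhood of $F_{\mu_0}$. If the cone were not $\mathcal V$, some distribution $Y\notin\kk$ would be non-negative on it. By Lemma \ref{pancake}, $Y$ would be expanding. So the cone is $\mathcal V$, and every stack is a summand of a balanced one.

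Among balanced stacks with summand $\mu_0$, choose $\mu$ with $\dim\ker Q_\mu$ minimal. Let $X\in\ker Q_\mu$. Then $Q_{\mu'}(X)=0$ for all balanced $\mu'$, since otherwise $Q_\mu+sQ_{\mu'}$ has a smaller kernel for small $s>0$. Therefore, for an arbitrary stack $\mu'$, the number $Q_{\mu'}(X)$ is a linear function of $F_{\mu'}\in\mathcal V$. This function is bounded near $F_{\mu_0}$, hence continuous.

Apply Lemma \ref{pancake} to two densities whose difference is a spherical harmonic of degree four on each fibre. The limiting forces depend only on second moments, so they agree. Thus the integrand of \eqref{Q1} for $X$, as a function of $\nu$, has no component of degree four. This integrand equals $-S(X)(\nu,\nu)^2$ plus a polynomial of degree at most two. So the irreducible polynomial $|\nu|^2$ divides $S(X)(\nu,\nu)^2$. It follows that $S(X)=\lambda g$ for a function $\lambda$, and that $X$ is smooth.

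Let $Y\in C_c^\infty(U)$. Differentiate the first variation of $\mu$ along the conformal flow of $X$. Since $F_\mu=0$, we get
\[0=Q_\mu(X,Y)=n\int(\nabla\lambda\cdot\nu)(Y\cdot\nu)\,d\mu .\]
As $\mu$ is full, $\lambda$ is constant. So $X$ or $-X$ is expanding, and $X\in\kk$.
\end{proof}

\section{Connectors}\label{s:conn}

\subsection{The Euclidean model}
Suppose that any $m$ of the unit vectors $\nu_1,\dots,\nu_q\in\R^m$ are independent. Let $\cc\in\R^q$ be a unit vector with $\sum\cc_i\nu_i=0$. Its sign will not matter.

\begin{proposition}\label{model}
There is a non-empty, open, rotation invariant set $\mathcal O$ of such tuples, and a smooth invariant function $\lambda>0$ on $\mathcal O$, with the following property. Let $(\nu_i)\in\mathcal O$, $b\in\R^q$ and $s=\cc\cdot b\neq0$. Then there is a connected, complete, nondegenerate, immersed minimal hypersurface with $q$ planar ends, having normals $\nu_i$, heights $b_i$ and fluxes
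\begin{equation}\label{law}
a_i=-\lambda|s|^{n-2}s\,\cc_i .
\end{equation}
It depends smoothly on these data.
\end{proposition}

\begin{proof}
\emph{Step 1. Gluing.} We attach small catenoids to a large one, compare \cite{FP}. Take a catenoid $\cC_0$ of waist $s_0$, with ends numbered $1,2$. Take points $p_3,\dots,p_q\in\cC_0$ whose normals, together with the axis, form a basis. Take also numbers $s_j>0$. Let these $qm$ parameters range over a small closed ball.

At $p_j$ place a catenoid of waist $\epsilon s_j$, with axis the normal line and one end asymptotic to $T_{p_j}\cC_0$. To this end add the function whose graph is $\cC_0$, starting at distance $C\epsilon$. Cut off its decaying part at a fixed distance. The other end is end number $j$.

Let $\mathsf r$ be comparable to $|x-p_j|$ on the $j$-th small catenoid, and to $1+|x|$ elsewhere. The mean curvature has bounded support and is $O((\epsilon/\mathsf r)^{n-1})$. In the spaces with weight $\mathsf r^\beta$, $\beta=-1/4$, its norm is $O(\epsilon^2)$.

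We also allow the ends $2,\dots,q$ to tilt. For $j\geq3$ a tilt by an angle $\phi$ is given the norm $\epsilon^{1-\beta}|\phi|$. On a catenoid, Green's formula pairs the tilts of one end nondegenerately with the horizontal translations. So the linearized operator now has a right inverse on each catenoid. On $\cC_0$ this remains true with the weight $|x-p_j|^\beta$, because $2-n<\beta<0$.

Split a right hand side at $\mathsf r=\epsilon^{1/2}$ on each glued end. Apply these inverses, and patch them by logarithmic cutoffs between $\epsilon^{3/4}$ and $\epsilon^{1/4}$. The error is $O(1/|\log\epsilon|)$, so there is a uniformly bounded right inverse. The quadratic terms have norm $O(\epsilon^{\beta-1})$, and $\epsilon^2\epsilon^{\beta-1}\to0$. A contraction gives minimal hypersurfaces that depend continuously on the parameters. The linearized operator, with tilts, is surjective on each of them.

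\emph{Step 2. The asymptotic planes fill an open set.} The first variation formula for translations gives $\sum a_i\nu_i=0$. So, given the other normals, the ratios $a_j/a_1$ with $j\geq3$ are local coordinates for $\nu_2$. Describe the asymptotic planes $\Pi_i$ by the coordinates
\[\big(\Pi_1,\ b_2,\ (\Pi_j)_{j\geq3},\ (\epsilon^{1-n}|a_j/a_1|)_{j\geq3}\big).\]
Fluxes can be computed at the waists. So as $\epsilon\to0$ the last two entries converge uniformly to $T_{p_j}\cC_0$ and $(s_j/s_0)^{n-1}$, and the first two to those of $\cC_0$.

The limit map is a local diffeomorphism. Indeed, $\Pi_1$ and $b_2$ determine $\cC_0$ up to a horizontal translation. The normals determine the points $p_j$ on it, and the heights of the $n$ tangent planes then determine the translation. By degree theory, for small $\epsilon$ the tuples of asymptotic planes fill an open set. Fix such an $\epsilon$.

\emph{Step 3. Nondegeneracy.} Allow all ends to tilt and translate. By surjectivity, the nearby minimal hypersurfaces form a finite dimensional manifold. By Sard's theorem, one of our hypersurfaces is a regular point of the map to the asymptotic planes and has normals in general position. There every motion of the ends is realized by a Jacobi field. So $J$ is surjective on $C^{2,\alpha}_\beta$ alone, and hence injective.

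For the catenoid $\sum a_ib_i<0$, and this persists for small $\epsilon$. Since $(a_i)$ is a multiple of $\cc$, we get $s\neq0$ and \eqref{law} with $\lambda>0$. The implicit function theorem and rotations give $\mathcal O$. Translations, and dilations of either sign, give all $b$ with $s\ne0$.
\end{proof}

\subsection{Connectors as forces}
Let $\gamma(n)>0$ be sufficiently small and let $\tau\to0$. We use the scales
\[R=\tau^{-\gamma},\qquad \tau\ll\rho=R\tau\ll r_1=\tau^{4/5}\ll r=\tau^{3/5}\ll\ell=\tau^{1/2}.\]
Let $\iota:\Sigma\to M$ be an immersed hypersurface near $U$ with $|\nabla^jA|\le Cr_1^{-j}$ for $j\le5$. For $\by=(y_1,\dots,y_q)\in\Sigma^q$ put
\begin{equation}\label{site}
x=\iota(y_1),\qquad z_i=\tau^{-1}\exp_x^{-1}\iota(y_i),\qquad s=\sum\cc_i\,\nu_i\cdot z_i ,
\end{equation}
where $\nu_i$ is $\nu(y_i)$ transported to $x$. We call $\by$ a \emph{site} if $|z_i|\le C$, $1/2\le|s|\le3$, and $(\nu_i)$ lies in a fixed compact subset of $\mathcal O$. The points $y_i$ are its \emph{pins}, and $a_i$ is given by \eqref{law}.

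Fix a partition of $\Sigma$ into cells of diameter at most $\rho$ and area at least $c\rho^n$. Let $\bar v_i$ be the mean of $v$ over the cell of $y_i$. Put
\[[v]_1^2=\rho^{2-n}\sum_i\int_{B_{2\rho}(y_i)}|\nabla v|^2,\qquad[v]^2=[v]_1^2+\rho^{-n}\sum_i\int_{B_{2\rho}(y_i)}v^2 .\]
We allow metrics $g'$ with $\|g'-g\|_{C^3}\le\tau$. Graphs are still defined using $g$, and $\cM$ is computed using $g'$. Ambient norms in the next lemma are taken on $B_{C\rho}(x)$.

\begin{lemma}\label{force}
Let $\|u\|_{2,\alpha;\rho}\le c\tau$ on the discs $B_{2\rho}(y_i)$. There is a function $\Phi_\by=\Phi_\by(u,g')$, supported in the discs of radius $\rho/2$, with the following properties. Estimates involving derivatives are at $g'=g$.
\begin{enumerate}
\item If $\cM(u)=\Phi_\by$ on the discs $B_{2\rho}(y_i)$, then the graph of $u$ over the discs $B_{\rho/2}(y_i)$ can be replaced by a connected piece, so that the result is smooth and minimal there.
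\item $\|D_u^j\Phi_\by\|_{0,\alpha;\rho}\le C\tau^{n-1-j}\rho^{-n}$ for $j\le2$. Moreover
\[|D_u\Phi_\by v|\le C\tau^{n-2}\rho^{-n}[v],\qquad |D_g\Phi_\by\dot g|\le R^C\tau^{-1}\|\dot g\|_{3;\rho}.\]
\item On the $i$-th disc, $\int\Phi_\by(0,g)=\tau^{n-1}(a_i+O(R^{-1/2}))$ and
\begin{multline*}
\tau^{2-n}\int D_u\Phi_\by v=-(n-1)\lambda|s|^{n-2}\cc_i(\cc\cdot\bar v)\\
+O\big([v]_1+(R^{-1/2}+\tau^{-1}\|u\|_{2,\alpha;\rho})[v]\big).
\end{multline*}
\item $\int\Phi_\by Y^\sharp(u)=n_1+n_2$, where $|n_1|\le C\rho^n\sup|\mathcal L_Yg'|$ and
\begin{align*}
|Dn_1(v,\dot g)|&\le R^C\tau^{n-1}\big(([v]+\tau\|\dot g\|_{3;\rho})\|\nabla Y\|_{1;\rho}+\tau\sup|Y||\nabla\dot g|\big),\\
|n_2|&\le C\tau^{n-1}\rho\,\|Y\|_{1;\rho}\sup|\cM(u)-\Phi_\by|.
\end{align*}
\end{enumerate}
The first two derivatives of $\Phi_\by$, $n_1$ and $n_2$ in $(u,g')$ are bounded by a power of $1/\tau$, times $\|Y\|_{C^3}$ in the last two cases.
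\end{lemma}

\begin{proof}
Let $\hat u_i$ be the minimal graph over $B_{2\rho}(y_i)\setminus B_{\rho/2}(y_i)$ with the boundary values of $u$. Everything below depends on $u$ only through $\hat u_i|_{\partial B_\rho}$. By interior estimates, the derivative of these data in the direction $v$ is $O([v])$ in $\|\cdot\|_{2,\alpha;\rho}$. Let $h_i$ be the minimal graph over $B_\rho(y_i)$ with these boundary values.

Rescale so that $\tau=1$. First suppose that the metric and the discs are flat. Then $|\nabla^jh_i|\le CR^{-j}$. Take the model of Proposition \ref{model} with heights $\nu_i\cdot z_i+h_i(0)$, and fluxes $a_i'$. On its $i$-th end, outside a fixed compact set, add $h_i-h_i(0)$. Subtract there the harmonic extension of the values of its decaying part on $\partial B_R$, which is $O(R^{2-n})$.

The result has the same boundary as the $h_i$. The nonlinear terms of the minimal graph equation are cubic, so its mean curvature is $O(R^{-1}(1+|x|)^{-n})$. Correct it by a contraction with $\beta=5/2-n$. We obtain a minimal hypersurface $\cC$ whose ends, for $R/8\le|x|\le R$, are the graphs of
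\[h_i'=h_i+a_i'(\mathsf g-\mathsf g(R))+O(R^{3/2-n}).\]
The error bound holds in $\|\cdot\|_{2,\alpha;R}$, and also after two differentiations in the boundary data. All maps in this construction have derivatives bounded by powers of $R$. So it persists in the curved case, with additional errors $O(\tau R^C)$. These are negligible for small $\gamma$.

Undo the scaling. Let $\chi=0$ on $B_{\rho/4}$ and $\chi=1$ outside $B_{\rho/2}$. Put
\[\tilde u_i=h_i+\chi(h_i'-h_i),\qquad\Phi_\by=\cM(\tilde u).\]
The integral of $\Phi_\by$ over a disc is the flux of $h_i'$, up to the curvature errors. The derivative of $h_i(0)$ is $\bar v_i+O([v]_1+R^{-1}[v])$. This proves (2) and (3).

Apply the linear estimate for differences of solutions, first to $u-\hat u$ on the annulus and then to $u-\tilde u$ on $B_\rho$. It gives
\[\|u-\tilde u\|_{1;\rho}\le C\rho^2\sup|\cM(u)-\Phi_\by|.\]
This proves (1). It also proves the bound on $n_2$, if we set $n_1=\int\Phi_\by Y^\sharp(\tilde u)$. Finally, $\cC$ is minimal and agrees with the graph of $\tilde u$ near the boundary. Hence
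\[n_1=\int_{\mathrm{graph}\,\tilde u}\dv Y-\int_{\cC}\dv Y,\]
with tangential divergences for $g'$. Both areas are $O(\rho^n)$, and the bounds on $n_1$ follow.
\end{proof}

\section{Gluing the leaves}\label{s:glue}

Fix $\mu$ as in Proposition \ref{balanced}. Let $L$ be large, and put $\delta=\tau^L$ and $N=\delta^{-2}$. In a bound written $\tau^{-C}$, the exponent does not depend on $L$.

Let $U'=\{x\in U:\dist(x,\partial U)>2r\}$. Let $\eta$ be a cutoff at scale $r$ which equals $1$ on $U'$ and vanishes within distance $r$ of $M\setminus U$.

\subsection{The sheets}
The construction depends on a parameter $f$ in the compact convex set
\[\mathcal B=\{f\in C^0(W):\ |f|+r|\nabla f|\le R^{-1/10},\ f=0\text{ where }\eta=0\}.\]
Put $\tilde f=f-\eta k\cdot\nu$, with $k\in\kk$ chosen so that the field $\sum_{W_x}\vartheta\tilde f\nu$ is orthogonal to $\kk$. Apply to this field a right inverse $L^p\to W^{2,p}_0$ of $\sL$, and mollify at scale $r_1$. The result $\psi$ satisfies $\|\psi\|_{C^{j+2}}\le CR^{-1/10}r_1^{-j-m/p}$.

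Deform the summand $\mu_0$ by $\psi$. From now on $t,\nu,\vartheta,H$ refer to the deformed leaves, which are minimal outside $N_r(U)$. For large $p$ they satisfy $|\nabla^jA|\le Cr_1^{-j}$, and $h=H-\tilde f$ satisfies
\begin{equation}\label{net}
\Big\|\sum_{W_x}\vartheta h\nu\Big\|_{1;r_1}\le R^{-1/8}.
\end{equation}
Indeed, the quadratic errors are $O(R^{-1/5}r_1^{-2m/p})$, and mollification contributes $O(r_1/r)$.

For $t\in\delta\mathbb Z$ take $\lfloor\theta(t)/\delta\rfloor$ copies of the corresponding leaf, and call them \emph{sheets}. Let $\Sigma$ be their disjoint union and put $\mu_N=N^{-1}\Hn|_\Sigma$. Integral norms on $\Sigma$ refer to $\mu_N$.

We extend a function on a sheet to the slab $[t,t+\delta)$, constantly along $I_j$. Each copy then counts as a point of $W_x$ with weight $\delta|\nabla t|$. Passing between sheets, slabs and the continuous family causes errors $\delta\tau^{-C}$ in the forms below. We omit these errors.

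\subsection{The sites}
Fix a rotation invariant $0\le\chi\in C_c^\infty(\mathcal O)$, not identically zero. For $x\in\overline U$ define a symmetric operator $\sB$ on $L^2(W_x,\vartheta)$ by
\[\langle\sB\varphi,\varphi\rangle=\sum_{(w_i)\in W_x^q}\chi(\nu_1,\dots,\nu_q)\Big(\sum_i\cc_i\varphi(w_i)\Big)^2\prod_i\vartheta(w_i).\]
It has the form
\[\sB\varphi(w)=B_0(x,\nu(w))\varphi(w)-\sum_{w'\in W_x}B_1(x,\nu(w),\nu(w'))\vartheta(w')\varphi(w'),\]
which we also use where $\vartheta(w)=0$. The coefficients are uniformly Lipschitz, and $B_0\geq c$ by fullness. Also $B_1$ vanishes when its two normals are nearly parallel.

The kernel of $\sB$ consists of the functions $X\cdot\nu$ with $X\in T_xM$. To see this, let $\sB\varphi=0$. On each tuple with $\chi\prod\vartheta>0$ we have $\varphi=X\cdot\nu$ for a unique $X$. Changing one entry of the tuple does not change $X$. By fullness and the connectedness of $SO(m)$, one $X$ serves the whole fibre. By compactness the spectral gap is uniform.

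So by \eqref{net} there is a function $\varphi$ with
\begin{equation}\label{phi}
\|\varphi\|_{1;r_1}\le C,\qquad\|h-\sB\varphi\|_{1;r_1}\le CR^{-1/8}\quad\text{over }U.
\end{equation}

Fix a constant $\Lambda>q\sup|\varphi|$. Let $\phi(\nu,z)\geq0$ be smooth and rotation invariant. Take it even and compactly supported in $z=(z_2,\dots,z_q)$, supported where $1\le|s|\le2$, and normalized by $\lambda\int\phi|s|^{n-1}dz=1$. In the notation \eqref{site}, take a Poisson process of sites in $\Sigma^q$ with intensity
\begin{equation}\label{int}
N\tau^{1-n-m(q-1)}\,\eta(x)\,\chi\,\phi\,\Big(\Lambda|s|-\operatorname{sgn}(s)\sum\cc_i\varphi(y_i)\Big)\,d\mu_N^{\otimes q}.
\end{equation}
The expected number of pins per unit area is $O(\tau^{1-n})$.

Two sites \emph{collide} if they have pins on the same sheet at distance less than $10\rho$. We measure this distance on the undeformed leaf, so that it does not depend on $f$. Discard all sites that collide with another. Summing over the retained sites, put
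\begin{gather*}
\Phi=\sum\Phi_\by,\qquad\cE(u,g')=\cM(u)-\Phi(u,g'),\\
\sT(v)=N^{-1}\sum(n-1)\lambda|s|^{n-2}\tau^{n-2}(\cc\cdot\bar v)^2 .
\end{gather*}
By Lemma \ref{force}(1), a zero of $\cE$ gives a closed immersed minimal hypersurface for $g'$.

Put $\Lambda'=(n-1)\Lambda/\tau$, and let $j_r$ be a mollifying kernel at scale $r$. The averaged stiffness is described by
\begin{gather*}
\sT_0(v)=\Lambda'\int_U\eta\langle\sB v,v\rangle,\qquad\kappa=\Lambda'\eta B_0,\\
\cK v(w)=\Lambda'\eta(x)\int B_1(x,\nu(w),\nu(w'))\,j_r(x,\iota w')\,v(w')\,d\mu_N(w'),\qquad x=\iota w .
\end{gather*}
Let $e(v)$ be the integral over $U'$ of the squared distance in $L^2(W_x)$ from $v$ to $\{X\cdot\nu\}$. Functions of mean zero on the copies of a leaf are multiplied by $B_0$, so the spectral gap persists with copies. Thus
\begin{equation}\label{gap}
\sT_0(v)\geq c\tau^{-1}e(v),\qquad\|\cK v\|_{1;r}\le\min\big(C\tau^{-1}\sup|v|,\ \tau^{-C}\|v\|_{L^2}\big).
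\end{equation}

\subsection{Estimates on one sheet}
Let $\Sigma_\ell$ be the part of $\Sigma$ in $N_\ell(U)$. The sheets are strictly stable outside $U$, so
\begin{equation}\label{stable}
\int vJv\,d\mu_N+C\|v\|^2_{L^2(U')}\geq c\|v\|^2_{H^1}.
\end{equation}
They are uniformly transverse to $\partial U$. With the Poincar\'e inequality at scale $\ell$, this gives
\[\|v\|_E^2:=\int v(J+\kappa)v\,d\mu_N\asymp\|v\|_{H^1}^2+\tau^{-1}\|v\|^2_{L^2(U')}\asymp\|v\|_{H^1}^2+\tau^{-1}\|v\|_{L^2(\Sigma_\ell)}^2 .\]
Let $G=(J+\kappa)^{-1}$. Comparison with the operator in \eqref{stable} shows that $0\le G(y,y')\le Cd(y,y')^{2-n}$. With $\varrho=\min\{c,\rho+\dist(\cdot,N_r(U))\}$, define
\begin{align*}
\|u\|&=\tau^{-1}\big(\|u\|_{2,\alpha;\varrho}+\sup(G|\nabla u|^2)^{1/2}\big),\\
\|\sigma\|'&=\tau^{-1}\big(\|\varrho^2\sigma\|_{0,\alpha;\varrho}+\sup G|\sigma|\big).
\end{align*}

\begin{lemma}\label{green}
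\begin{enumerate}
\item If $\sigma\geq0$ is supported in $\Sigma_\ell$, then
\[\sup G\sigma\le C\sup_y\int_{B_\ell(y)}d(y,\cdot)^{2-n}\sigma,\qquad\int\sigma v^2d\mu_N\le\sup(G\sigma)\|v\|_E^2 .\]
\item If $a=\tau^{-1}\sup|G\sigma|$, then
\[\|G\sigma\|\le C\big(\sqrt{a\|\sigma\|'}+\tau^{-1}\|\varrho^2\sigma\|_{0,\alpha;\varrho}\big)\le C\|\sigma\|'.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G\kappa=1+GV\le C$, and the potential is $O(\ell^{-2})$. Cover $\Sigma_\ell\setminus B_{C\ell}(y)$ by $\ell$-balls with bounded overlap. By Harnack's inequality, the suprema of $G(y,\cdot)$ on these balls add up to at most $C\tau\ell^{-n}=C\ell^{2-n}$. This gives the first bound. The second holds because the spectral radius of $v\mapsto G(\sigma v)$ is at most $\sup G\sigma$.

For (2), let $u=G\sigma$. Use the Schauder estimates at scale $\varrho$, and apply $G$ to the identity $(J+\kappa)u^2=2u\sigma-2|\nabla u|^2+(V-\kappa)u^2$.
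\end{proof}

\subsection{Estimates for the random sites}

\begin{lemma}\label{random}
The following hold with probability tending to $1$, uniformly in $f$.
\begin{enumerate}
\item Each ball of radius $d\in[\rho,\ell]$ in $\Sigma$ contains at most $Cd^n\tau^{1-n}+CR^{1/4}$ pins. At most $R^{-1}d^n\tau^{1-n}+CR^{1/4}$ of them belong to discarded sites.
\item $\sup|G(\eta\sB\varphi-\Phi(0,g))|<C\tau R^{-1/2}$.
\item The bilinear forms $\sT$, $\sT_0$ and $\kappa-\cK$ differ by less than $R^{-1/4}$ with respect to $\|\cdot\|_E$.
\end{enumerate}
\end{lemma}

We call such samples \emph{good}. Put $\varpi=\tau^{n-1}\rho^{-n}\sum 1_{B_{2\rho}(y)}$, summed over all pins $y$. By (1) and Lemma \ref{green},
\begin{equation}\label{sums}
G\varpi\le C\tau,\qquad \frac{\tau^{n-2}}N\sum[v]^2\le C\|v\|_E^2,\qquad\frac{\tau^{n-2}}N\sum[v]_1^2\le \frac CR\|v\|_E^2,
\end{equation}
where the sums are over retained sites. The discarded pins contribute only $O(\tau R^{-3/4})$ to $G\varpi$.

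\begin{proof}
It suffices to check $N\tau^{-C}$ events. We show that each fails with probability smaller than any power of $\tau$.

(1) The first claim is Bernstein's inequality. A given site collides with $O(\rho^n\tau^{1-n})=O(\tau R^n)$ others on average. Let $Z$ count the colliding pairs whose first site has a pin in the ball, and put $Z_0=\tau R^nd^n\tau^{1-n}$. In Mecke's formula for $\mathbb EZ^j$, each connected cluster of sites contributes a factor $O(Z_0)$, by integration along a spanning tree. So $\mathbb EZ^j\le C_j(1+Z_0)^j$. Markov's inequality with large $j$ gives $Z\le R^{1/4}(1+Z_0)$.

(2) Give each pin the weight $\tau^{n-1}a_i$, and compute the expected density of these weights from \eqref{law} and \eqref{int}. Freezing the coefficients costs $O(\tau/r_1)$. The term with $\Lambda$ is odd in $z$ and cancels. The other term gives $\eta\sB\varphi$.

Divide $\Sigma$ into cells of size $r$. Since $r^n\tau^{1-n}\geq\tau^{-1/5}$, Bernstein's inequality applies on each cell. By (1) and Lemma \ref{force}(3), the integral of $\eta\sB\varphi$ over a cell and the total force of its retained pins differ by $O(R^{-1/2}r^n)$. At distance more than $\sqrt{r\ell}$ from $y$, the function $G(y,\cdot)$ has relative oscillation $O(\sqrt{r/\ell})$ near a cell. These cells contribute $O(\tau R^{-1/2})$. By (1), the remaining ones contribute $O(r\ell+\tau R^{-3/4})$.

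(3) Including the discarded sites changes $\sT$ by $O(R^{-3/4})$. It is then a Poisson sum of non-negative forms of rank one. Each has norm $O(R^{2-n})$, by Lemma \ref{green}(1). They all factor through the $N\tau^{-C}$ cell averages, and their expected sum is bounded. By Bernstein's inequality, the sum is within $R^{-1/3}$ of its mean.

In the mean, replace $\bar v_i$ by $v(y_i)$, at a cost $O(\rho/\ell)$, and freeze the coefficients. The term with $\varphi$ is now odd and cancels. The diagonal terms give $\kappa$.

The off-diagonal terms, and also $\cK$, are averages of integrals
\[\tau^{-1}\int a(x)v(x)v'(x+\xi)\,dx,\qquad|\xi|\le Cr,\]
in charts. Setting $\xi=0$ gives in both cases the off-diagonal part of $\sT_0$. Here $v$ and $v'$ have $L^2$ derivatives along two foliations, which are uniformly transverse on the support of $a$. Write $\xi$ as the sum of two Lipschitz fields, tangent to the first foliation and to the translate of the second. Differentiate in the length of $\xi$, and integrate the first component by parts. The change in the integral is at most
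\[Cr\tau^{-1}\int|\nabla v||v'|+|v||\nabla v'|+(1+|\nabla\eta|)|v||v'|\le C\frac r\ell\|v\|_E\|v'\|_E,\]
where the integral is over the support of $a$ and $v'$ is translated. For the term with $\nabla\eta$ we used Lemma \ref{green}(1) on a layer of width $Cr$.
\end{proof}

\subsection{The modified equation}
Define
\[\cF(u)=\cE(u,g)+\cK u-\tilde f.\]

\begin{lemma}\label{frozen}
For a good sample, $\cF$ has a unique zero $u$ with $\|u\|<R^{-1/9}$. It satisfies $\|v\|\le C_L\|D\cF(u)v\|'$ for all $v$. If two good samples differ by $d$ sites, then their solutions differ by at most $\tau^{-C}(d/N)^{1/2}$ in $\|\cdot\|_E$.
\end{lemma}

\begin{proof}
\emph{The error.} Write
\[\cF(0)=(1-\eta)h+\eta(h-\sB\varphi)+(\eta\sB\varphi-\Phi(0,g)).\]
The first term is bounded and supported in a layer of width $Cr$. By Lemma \ref{green}, \eqref{phi} and Lemma \ref{random}(2),
\[\|G\cF(0)\|\le C(r/\ell+R^{-1/8}+R^{-1/4}).\]

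\emph{The quadratic terms.} We claim that $\|D^2\cF(u)(v,v)\|'\le C$ for $\|u\|\le c$ and $\|v\|\le1$. For $\Phi$ this follows from Lemma \ref{force}(2) and \eqref{sums}. The leading coefficients of $\cM$ are even in $\nabla u$, so
\[|D^2\cM(u)(v,v)|\le C\tau^2\varrho^{-2}+C\tau\varrho^{-2}(|\nabla u|^2+|\nabla v|^2),\]
with the corresponding H\"older bound. The first term is at most $C$ on $\Sigma_\ell$ and at most $C\tau$ elsewhere. The second is controlled by the last term in $\|\cdot\|$. So $G$ of both is $O(\tau)$.

\emph{The linear term.} Let $\|u\|\le R^{-1/9}$. As a bilinear form, $D\cM(u)-J$ has coefficients $O(|u|+|\nabla u|)$. By Lemma \ref{force}(2),(3) and \eqref{sums},
\begin{equation}\label{DPhi}
-\int v'\,D_u\Phi\,v\,d\mu_N=\sT(v,v')+O(R^{-1/9})\|v\|_E\|v'\|_E .
\end{equation}
So Lemma \ref{random}(3) gives
\begin{equation}\label{mono}
\|GD\cF(u)-I\|_E\le CR^{-1/9}.
\end{equation}

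The operator $T=GD\cF(0)-I=G(\cK-\kappa-D_u\Phi)$ is bounded for $\|\cdot\|$. It satisfies $\|Tv\|\le\tau^{-C}\|v\|_{C^1}$. Interpolate $C^1$ between $L^2$ and $C^{2,\alpha}$. This gives, for some $c>0$,
\[\|T^{j+1}\|\le N\tau^{-C}(CR^{-c})^j .\]
The right side is less than $1/2$ for some $j=j(L)$ and all small $\tau$. Hence $\|(I+T)^{-1}\|\le C_L$.

A contraction now gives a zero with $\|u\|\le C_LR^{-1/8}$, together with the bound on $D\cF(u)^{-1}$. By \eqref{mono}, $\cF$ is uniformly monotone for $\|\cdot\|_E$. This gives uniqueness. It also gives the last claim, because by Lemma \ref{random}(1) the retained sites of the two samples differ in at most $d\tau^{-C}$ elements.
\end{proof}

\subsection{The choice of the parameter}

\begin{proposition}\label{approx}
Given $L_1$, the following holds for large $L$ and small $\tau$. There is $f\in\mathcal B$ and a good sample whose solution $u_*$ satisfies $\|\cE(u_*,g)\|_{C^{0,\alpha}}\le\tau^{L_1}$.
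\end{proposition}

\begin{proof}
By \eqref{gap}, $\cK u\in\mathcal B$ for every good sample. Fix $f$ and $w\in W$. Consider the good samples for which $\cK u(w)$ is at most its median. The total intensity is at most $N\tau^{-C}$. Apply the Poincar\'e and Chebyshev inequalities to the number of sites that must be changed to reach this set. This number is at most $N^{3/4}$, outside an event of probability $\tau^{-C}N^{-1/2}$. The same holds for the samples with $\cK u(w)$ at least the median.

So, by Lemma \ref{frozen}, $\cK u(w)$ is within $\tau^{-C}N^{-1/8}$ of its median on the good samples outside these events. Use this on a net of $CN^{1/4}$ points $w$, together with the Lipschitz bound in $\mathcal B$. We find $f'\in\mathcal B$ such that, with probability greater than $1/2$, the sample is good and
\[\sup|\cK u-f'|<\epsilon:=\tau^{-C}N^{-1/(4m)} .\]
Call such an $f'$ \emph{typical} for $f$. Two typical functions differ by less than $2\epsilon$.

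A typical function stays typical for nearby $f$. Indeed, identify the sheets with the fixed manifolds $\Gamma_j$, and use partitions independent of $f$. The law of the sample is then continuous in total variation. For a fixed sample, goodness is an open condition and $u$ is continuous in $f$.

A partition of unity gives a continuous map $\mathcal B\to\mathcal B$ sending each $f$ to a convex combination of functions typical for $f$. By Schauder's theorem it has a fixed point. For this $f$, some good sample has $|\cK u-f|<3\epsilon$. Then
\[\cE(u,g)=-\eta k\cdot\nu+(f-\cK u).\]

It remains to bound $k\in\kk$. We have $\int\cM(u)k^\sharp=0$ on each sheet, and $n_1=0$ at each site. So Lemma \ref{force}(4) gives
\begin{equation}\label{kill}
\Big|\int\cE\,k^\sharp(u)\,d\mu_N\Big|\le C\rho\,|k|\sup|\cE| .
\end{equation}
By fullness, $\int\eta(k\cdot\nu)k^\sharp d\mu_N\geq c|k|^2$. Hence $|k|\le C\epsilon$. Interpolating with the Lipschitz bound proves the proposition.
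\end{proof}

\section{Correction to a minimal hypersurface}\label{s:final}

\subsection{Splitting off a vector field}
Let $w$ be a function on $\Sigma$. For $x\in U'$, let $X_0(x)\cdot\nu$ be the best approximation to $w$ in $L^2(W_x)$.

As in Section \ref{s:stack}, $\nabla^0X_0$ is a combination of the derivatives of $X_0\cdot\nu$ along the leaves, with Lipschitz coefficients, plus a term of order zero. Substitute $X_0\cdot\nu=w-(w-X_0\cdot\nu)$, averaged over the copies. Then Lemma \ref{param}, which holds uniformly on the domains $U'$, gives
\begin{equation}\label{split}
X_0=X_1+X_2,\qquad\|X_1\|_{H^1}\le C\|w\|_{H^1},\qquad\|X_2\|_{L^2}^2\le Ce(w).
\end{equation}

Extend $X_0$ to a fixed compact neighbourhood of $N_\varepsilon(U)$, by an operator bounded on $L^2$ and on $H^1$. Mollify at scale $\ell$. Call the result $X_w$ and put $v_w=w-X_w\cdot\nu$. Set
\[\mathcal N(w)=\|w\|_{H^1}^2+\tau^{-1}e(w),\qquad\|X\|_*^2=\int_M\sup_{B_\ell(x)}\Big(|X|+\sum_{j=1}^5\ell^{j-1}|\nabla^jX|\Big)^2dx.\]
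By \eqref{split}, $\|X_w-X_0\|^2_{L^2(U')}\le C\tau\mathcal N(w)$ and
\begin{equation}\label{dec}
\|X_w\|_*^2+\|v_w\|_E^2\le C\mathcal N(w).
\end{equation}

Let $k_X\in\kk$ be the orthogonal projection of $X$ for $\langle X,Y\rangle=\int_U(X\cdot\nu)(Y\cdot\nu)d\mu$. Let $g_X$ be the pullback of $g$ by the map $x\mapsto\exp_xX$. We will solve
\[\mathcal P(w):=\cE(u_*+v_w,\,g_{X_w})+\eta\,k_{X_w}\cdot\nu=0 .\]
The map $\mathcal P:C^{2,\alpha}\to C^{0,\alpha}$ is defined on a ball of radius $\tau^C$. Its second derivative there is at most $\tau^{-C}$.

\begin{proposition}\label{invert}
If $L_1$ is large and $\tau$ is small, then $D\mathcal P(0)$ is invertible, with inverse of norm at most $\tau^{-C}$. The exponent does not depend on $L_1$.
\end{proposition}

\begin{proof}
The difference $D\mathcal P(0)-D\cF(u_*)$ involves only $\cK w$ and $X_w$. So it is compact, and it maps $L^2$ to $C^{0,\alpha}$ with norm at most $\tau^{-C}$. By Lemma \ref{frozen}, $D\mathcal P(0)$ has index zero and
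\begin{equation}\label{apriori}
\|w\|_{C^{2,\alpha}}\le\tau^{-C}\big(\|D\mathcal P(0)w\|_{C^{0,\alpha}}+\|w\|_{L^2}\big).
\end{equation}
It therefore suffices to exclude a sequence with $\tau\to0$, $\mathcal N(w)=1$ and $\|D\mathcal P(0)w\|_{C^{0,\alpha}}\to0$. Write $X=X_w$ and $v=v_w$. Let $Q_N$ be the form \eqref{Q1} summed over the sheets and divided by $N$.

\emph{Step 1.} We claim that, uniformly for $\|Y\|_*+\|v'\|_E\le C$,
\begin{equation}\label{weak}
Q_N(X+v\nu,Y+v'\nu)+\sT(v,v')+\langle k_X,Y\rangle=o(1).
\end{equation}
Extend $\nu$ along normal geodesics. The integral
\[I=\int\cM(u)\big(v'+Y^\sharp(u)\big)d\mu_N\]
is the first variation of the graph of $u$ along $Y+v'\nu$, in the metric $g'$. We differentiate it at $(u_*,g)$ in the direction $(v,\mathcal L_Xg)$ in two ways.

Terms containing $\cE(u_*,g)$ are negligible, by Proposition \ref{approx} and \eqref{apriori}. Sums over sites are estimated by Cauchy--Schwarz. For this we use \eqref{sums}, and the fact that $\varpi\mu_N$ has bounded density on the $\ell$-balls of $M$.

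First differentiate geometrically. The derivative is the form \eqref{Q1} on the graph of $u_*$, plus the first variation of that graph along
\[\nabla_YX+v'\nabla_\nu X+v\nabla_\nu Y.\]
Since $|u_*|\le\tau$ and $|\nabla u_*|\to0$, the form is $Q_N+o(1)$. The first variation is computed from $\cM(u_*)=\Phi+\cE$, and $|\Phi|\le C\varpi$. So the terms with $v$ and $v'$ are $O(\ell)$. By Lemma \ref{force}(4), the term with $\nabla_YX$ is $O(\tau^{1-n}\rho^n/\ell)=O(R^n\ell)$.

Next substitute $\cM=\cE+\Phi$ before differentiating. The term with $\cE$ gives $-\langle k_X,Y\rangle+o(1)$. The term $\int\Phi v'$ gives $-\sT(v,v')+o(1)$ by \eqref{DPhi}, since $D_g\Phi$ contributes $O(R^C\ell)$. The remaining term is $N^{-1}\sum(Dn_1+Dn_2)$, and the part with $n_1$ is $O(R^C\ell)$.

For $n_2$, take a difference quotient with step $\tau^{L_1/2}$. The derivative of $\cE$ in our direction is bounded, so $\cE=O(\tau^{L_1/2})$ at both endpoints. Lemma \ref{force}(4) shows that the part with $n_2$ is $O(\rho)$. This proves \eqref{weak}.

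\emph{Step 2.} Take $(Y,v')=(X,v)$. By \eqref{Q2},
\[Q_N(X+v\nu)\geq\int wJw\,d\mu_N-C\|X\|_{L^2(U)}-o(1).\]
By Lemma \ref{random}(3) and \eqref{gap}, $\sT(v)\geq c\tau^{-1}e(w)-o(1)$. By \eqref{dec}, $\|w\|_{L^2(U')}\le C\|X\|_{L^2(U)}+o(1)$. Together with \eqref{stable} and \eqref{weak}, these give
\[1=\mathcal N(w)\le C\|X\|_{L^2(U)}+o(1).\]
So a subsequence of the fields $X$ converges weakly in $H^1$ to a field $X_\infty$ which is non-zero on $U$.

\emph{Step 3.} The deformed stacks converge to $\mu$ in $C^2$. Along a subsequence, the functions $v$, averaged over the copies, converge weakly together with their derivatives along the leaves. The limit $v_\infty$ vanishes over $U$.

Pass to the limit in \eqref{weak} with $Y$ fixed and smooth, and with $v'$ fixed, smooth and supported outside $\overline U$. For these test functions $\sT(v,v')=0$. Taking $Y=0$ shows that $X_\infty\cdot\nu+v_\infty$ is a Jacobi field outside $U$ on almost every leaf. Taking $v'=0$ then gives
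\[Q_\mu(X_\infty,Y)+\langle k_{X_\infty},Y\rangle=0\quad\text{for all }Y.\]
The choice $Y=k_{X_\infty}$ shows that $k_{X_\infty}=0$. So $X_\infty\in\ker Q_\mu=\kk$, and hence $X_\infty=0$ on $U$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $L_1$ large compared with the exponents above, then $L$, then $\tau$. By Propositions \ref{approx} and \ref{invert}, a contraction gives a zero $w$ of $\mathcal P$ of norm at most $\tau^{L_1-C}$.

Write $X=X_w$ and $u=u_*+v_w$. Then $\cE(u,g_X)=-\eta k_X\cdot\nu$. The pullback of $k_X$ by $\exp X$ is a Killing field of $g_X$ close to $k_X$. Using it as the test field in \eqref{kill} gives $c|k_X|^2\le C\rho|k_X|^2$. So $\cE(u,g_X)=0$.

By Lemma \ref{force}(1) we obtain a closed immersed hypersurface that is minimal for $g_X$. Its image $\Gamma$ under $\exp X$ is minimal for $g$, hence smooth. It lies in $N_\varepsilon(U)$.

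It remains to find a component of $\Gamma$ that is $\varepsilon$-dense in $U$. For each $\tau$, let $\Sigma'$ consist of the sheets belonging to some union of components. Fix a smooth field $Y$ with finitely many zeros in $\overline U$, and put $w'=1_{\Sigma'}Y\cdot\nu$.

A retained site has all or none of its pins in $\Sigma'$. So $\sT(w')=O(\rho^2/\tau)$, while $\|w'\|_E^2\le C/\tau$. By Lemma \ref{random}(3) and \eqref{gap}, $e(w')\to0$. By \eqref{split}, the best approximations to $w'$ subconverge in $L^2$ to a field $Y'\in H^1(U)$. Almost everywhere on the stack over $U$,
\[(Y'\cdot\nu)\big((Y'-Y)\cdot\nu\big)=0.\]
By fullness, $Y'(x)\in\{0,Y(x)\}$ for almost every $x$. Since $Y'\in H^1$ and $U$ is connected, $Y'\equiv0$ or $Y'\equiv Y$.

So the proportion of area in $U$ carried by any union of components can accumulate only at $0$ or $1$. Hence one component carries a proportion tending to $1$. Since $\mu_N\to\mu$ and $\mu$ has positive density on $\overline U$, this component is $\varepsilon$-dense in $U$ for small $\tau$. \qed

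\medskip
Corollary \ref{cor} follows from Theorems \ref{main} and \ref{rigid}, because a finite union of closed hypersurfaces is nowhere dense.

\end{document}
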